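\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\bS}{\mathbb S}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\ph}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
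\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Path}{Path}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator*{\colim}{colim}

\title{Ambidexterity characterizes the classifying spaces\\ of saturated fusion systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that homology and cohomology of the classifying space of a saturated fusion system agree for all $K(n)$-local and $T(n)$-local coefficient systems. We then prove a converse. Let $X$ be a connected space whose homotopy groups are finite $p$-groups and whose integral cohomology ring is finitely generated. Then $X$ is the classifying space of a saturated fusion system if and only if it is $K(n)$-locally ambidextrous for all $n\geq 1$, if and only if its $p$-complete dualizing spectrum is trivial. Neither a Sylow subgroup nor a transfer is assumed; both are constructed from the duality.
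\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{RSS}, Reeh, Schlank and Stapleton showed that the evaluation map on loops of $p$-power order is natural for all stable maps between classifying spectra of saturated fusion systems, and in particular for transfers. Their theorem belongs to a line of results, going back to \cite{BLO,Rag1}, which say that a saturated fusion system has the transfers of a finite group even when no group is present. The goal of this paper is to extend this principle from transfers to ambidexterity, and to show that in this form it characterizes saturated fusion systems.

After chromatic localization, a finite group $G$ has much more than transfers along injections. If $M$ is a $K(n)$-local or $T(n)$-local spectrum with a $G$-action, then the norm $M_{hG}\to M^{hG}$ is an equivalence \cite{GS,HS,Kuhn}. This is the first case of ambidexterity \cite{HL,CSY}, and it provides wrong-way maps along arbitrary homomorphisms. The norm is a sum over the finite set $\Omega BG$. For a fusion system $\cF$, the loop space $\Omega B\cF$ usually has homology in infinitely many degrees, and if $\cF$ is exotic there is no finite group to use instead.

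In the other direction, one would like to recognize the spaces $B\cF$ by homotopy theory alone. The criterion of Broto, Levi and Oliver \cite[Theorem 7.5]{BLO} starts from a finite $p$-group $S$ and a map $BS\to X$, and assumes among other things that the resulting fusion system is saturated. Miller proposed to start instead from such a map together with a stable transfer satisfying Frobenius reciprocity; see \cite{Rag2,RS}. We give a description closer to the definition of a $p$-compact group \cite{DW3}. It mentions no subgroup, and Sylow's theorem is one of its consequences.

\subsection*{In more detail\dots}

Fix a prime $p$. Let $\bS$ be the $p$-complete sphere and let $\bS[Y]$ be the $p$-completion of $\Sigma^\infty_+Y$. Call a space $X$ \emph{admissible} if it is connected, its homotopy groups are finite $p$-groups, and the ring $H^*(X;\Z)$ is finitely generated. The \emph{dualizing spectrum} of $X$, introduced by Klein \cite{Klein}, is the local system $D_X$ with
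\[
D_X(x)=\lim_{y\in X}\bS[\Path(x,y)]\simeq \bS[\Omega X]^{h\Omega X}.
\]
We say that $X$ is \emph{$\cC$-ambidextrous}, for a presentable $\infty$-category $\cC$, if the two functors $\colim_X,\lim_X\colon \Fun(X,\cC)\to\cC$ are equivalent. We call $\cC$ \emph{$1$-semiadditive at $p$} if it is stable, its mapping spectra are $p$-complete, and the norm maps of finite $p$-groups are equivalences in $\cC$. Examples are $\Sp_{K(n)}$ and $\Sp_{T(n)}$ for $n\geq1$.

\begin{theorem}\label{thmIntro}
The classifying space of a saturated fusion system is admissible. For an admissible space $X$, the following are equivalent.
\begin{enumerate}
\item[$(i)$] $X\simeq B\cF$ for a saturated fusion system $\cF$ on a finite $p$-group.
\item[$(ii)$] $D_X$ is equivalent to the constant local system $\bS$.
\item[$(iii)$] $X$ is $\cC$-ambidextrous for every $\cC$ that is $1$-semiadditive at $p$.
\item[$(iv)$] $X$ is $\Sp_{K(n)}$-ambidextrous for every $n\geq1$.
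\end{enumerate}
\end{theorem}

In particular, the $K(n)$-localization and the $T(n)$-localization of $\Sigma^\infty_+B\cF$ are self-dual. Every map $B\cF\to B\cF'$ therefore has a wrong-way map in these theories, compatibly with composition.

The implication $(i)\Rightarrow(ii)$ lifts to the sphere the Benson--Carlson duality for $C^*(B\cF;\mathbb F_p)$ proved by Cantarero, Castellana and Morales \cite{CCM}; see also \cite{BCHV}. Duality of the cohomology ring alone does not characterize fusion systems, as Example \ref{exFake} shows. Finite generation cannot be dropped either, since $K(\Z/p,2)$ satisfies $(iv)$ by \cite{HL}. The closest result to $(i)\Rightarrow(iii)$ that we know is the Tate vanishing theorem of Heuts and Patchkoria \cite{HP} for groups with a finite classifying space for proper actions. Their theorem, like Lemma \ref{lemAssembly} below, is an instance of twisted ambidexterity \cite{Cno}.

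Most of the work lies in the converse, which has three steps. First, finite generation implies that the constant local system on $X$ is built from finitely many cells $BP\to X$ of nonnegative dimension, where $P$ is a finite $p$-group. The proof follows the induction of Dwyer and Wilkerson over centralizers and central quotients \cite{DW2,DW3}. Second, self-duality and the Segal conjecture force the constant system to be a retract of a single cell $BS\to X$. This step is modeled on the description of the heart of a weight structure \cite{Bon}, and it produces both a Sylow subgroup and a fiberwise transfer. Third, we let this transfer act on the mapping spaces $\Map(BP,X)$, as stable maps act on $\Map(B(\Z/p^e)^n,-)$ in \cite{RSS}, but now for all $p$-groups $P$. The saturation axioms follow by counting modulo $p$. A fiberwise transfer is more structure than Miller's hypothesis provides, and we make no claim about his conjecture in its original form.

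\subsection*{Outline}
Section \ref{secRec} recalls what we need about fusion systems and pro-$p$ spaces. Section \ref{secTate} proves the form of the Segal conjecture that we use. Sections \ref{secCells}, \ref{secSylow} and \ref{secFusion} carry out the three steps above. Section \ref{secDual} computes the dualizing spectrum of a fusion system, and Section \ref{secAmbi} proves Theorem \ref{thmIntro} as Theorem \ref{thmMain}. Two auxiliary results are proved in the appendix.

\section{Recollections about fusion systems and pro-$p$ spaces}\label{secRec}

We write $k=\mathbb F_p$ and $H^*$ for cohomology with coefficients in $k$. The letters $P,Q,S$ denote finite $p$-groups, $V$ an elementary abelian $p$-group, and $Z$ a group of order $p$. All limits and colimits of spaces and spectra are homotopical.

A fusion system $\cF$ on $S$ is \emph{saturated} if every subgroup is $\cF$-conjugate to a subgroup $Q$ with the following two properties \cite[Definition I.2.2]{AKO}. It is \emph{fully automized}: $\Aut_S(Q)$ is a Sylow $p$-subgroup of $\Aut_\cF(Q)$. It is \emph{receptive}: every isomorphism $\psi\colon R\to Q$ in $\cF$ extends in $\cF$ to
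\[
N_\psi=\{x\in N_S(R)\mid \psi c_x\psi^{-1}\in\Aut_S(Q)\}.
\]
The classifying space $B\cF$ is the $p$-completed nerve of the centric linking system of $\cF$ \cite{BLO,Che}. It comes with a map $BS\to B\cF$, and we use the following facts.
\begin{enumerate}
\item[(F1)] $H^*(B\cF)$ is the ring of $\cF$-stable elements in $H^*(BS)$, and $H^*(BS)$ is finite over it \cite[Section 5]{BLO}. The group $\pi_1B\cF$ is a finite $p$-group \cite[Proposition 1.12]{BLO}, and the universal cover of $B\cF$ is again the classifying space of a saturated fusion system \cite[Theorem 4.4]{BCGLO}.
\item[(F2)] If the homotopy functor $P\mapsto BP$ on the centric orbit category of $\cF$ is lifted to spaces, the colimit of the lift is the nerve of a centric linking system \cite[Section 2]{BLO}, \cite[Section III.5]{AKO}.
\item[(F3)] The characteristic idempotent is a sum $\omega=\sum c_{P,\ph}[P,\ph]$ with $\ph\in\Hom_\cF(P,S)$ and $c_{P,\ph}\in\Z_p$. It equals its opposite, splits $\bS[B\cF]$ off $\bS[BS]$, and projects $H^*(BS)$ onto the stable elements \cite{Rag1,RS}. Moreover $\sum c_{P,\ph}[S/P]=[S/S]$ in the completed Burnside ring \cite[Lemma 5.1]{RSS}.
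\end{enumerate}

A space is \emph{$p$-finite} if it has finitely many components and finitely many nonzero homotopy groups, all of which are finite $p$-groups. A \emph{pro-$p$ space} is a pro-object $X=\{X_i\}$ of $p$-finite spaces. We put
\[
C^*(X)=\colim_i C^*(X_i;k),\qquad \bS[X]=\lim_i\bS[X_i],\qquad \Map(BP,X)=\{\Map(BP,X_i)\}.
\]
A space with finitely many components whose homotopy groups are finite $p$-groups is identified with its Postnikov tower. A map $BP\to X$ is a \emph{monomorphism} if it is essential on every subgroup of order $p$. The trivial group is allowed.
\begin{enumerate}
\item[(P1)] By the Eilenberg--Moore theorem, $C^*$ takes limits of pro-$p$ spaces to colimits of $E_\infty$-algebras over $k$ \cite{Lur}. In particular it takes totalizations to geometric realizations.
\item[(P2)] $H^*\Map(BV,X)$ is Lannes' $T_VH^*(X)$, and maps $BV\to X$ are classified by their effect on $H^*$ \cite{Lan,Mor}.
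\item[(P3)] Let $X$ be connected and let $g\colon BV\to X$. The zero set of $g^*H^{>0}(X)$ in $V\otimes\bar k$ is a union of rational subspaces $W$, as is the zero set of any homogeneous ideal invariant under the reduced powers \cite{Ser}. On each such $W$ the map $g$ is null, by (P2) and because $H^*(BW)$ has no nonzero nilpotent unstable submodule. Thus $g$ is a monomorphism if and only if $H^*(BV)$ is finite over $H^*(X)$. If $H^*(X)$ is Noetherian, there are finitely many such monomorphisms up to isomorphism, and every homogeneous prime of $H^*(X)$ is pulled back along one of them \cite{Rec,BZ}.
\item[(P4)] Let $X$ be connected with $H^*(X)$ Noetherian. Let $\cA$ be the category of pairs $(V,f)$, with $V\neq1$ and $f\colon BV\to X$ a homotopy class of monomorphisms; its morphisms are the injections compatible with these classes. Put $C_f=\Map(BV,X)_f$. Then $H^*(C_f)$ is finite over $H^*(X)$. The map $H^*(X)\to\lim_\cA H^*(C_f)$ has finite kernel and cokernel, and $\lim^s_\cA H^*(C_f)$ is finite for each $s>0$ \cite[Section 1 and Corollary 3.10]{Henn}.
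\end{enumerate}

For a $p$-finite space $X$, let $\Loc(X)$ be the $\infty$-category of local systems of spectra whose fibers have finitely many nonzero homotopy groups, all finite $p$-groups. For a pro-$p$ space put
\[
\Loc(X)=\colim_i\Loc(X_i),\qquad \cD(X)=\mathrm{Pro}(\Loc(X)).
\]
The stable $\infty$-category $\cD(X)$ has all limits and colimits. A bounded below $p$-complete local system $M$ of finite type defines the object $\{\tau_{\leq j}(M/p^j)\}$. When $X$ is a connected space whose homotopy groups are finite $p$-groups, this embeds such local systems fully faithfully in $\cD(X)$, and we do not distinguish the two.

Let $\bS_X\in\cD(X)$ be the constant sphere. For $f\colon Y\to X$ the functor $f^*$ has a left adjoint $f_!$, and we write
\[
[Y]=f_!\bS_Y,\qquad \e\colon[Y]\to\bS_X.
\]
This is the fiberwise suspension spectrum of $Y$, formed levelwise, so it is compatible with base change. Put $H^*(M)=\pi_{-*}\Map(M,k)$, so that $H^*([Y])=H^*(Y)$. If $X$ is connected, then $k$ generates $\Loc(X)$ as a thick subcategory, because $p$-groups act unipotently on $k$-vector spaces. Hence $H^*$ detects equivalences in $\cD(X)$.

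\begin{lemma}\label{lemFreeCells}
Let $X$ be connected and $M\in\cD(X)$. If $H^*(M)$ is finite and vanishes in degrees below $n$, then $M$ is a finite iterated extension of objects $\Sigma^m[\pt]$ with $m\geq n$.
\end{lemma}

\begin{proof}
Let $m$ be least with $H^m(M)\neq0$. An object of $\Loc(X)$ with homotopy in degrees below $m$ is built from the $\Sigma^jk$ with $j<m$, so every map from $M$ to it is null. Thus $M$ is represented by a system of $m$-connective objects $M_i$. A nonzero class in $H^m(M)$ is then nonzero on $\lim_i\pi_m(M_i)_x=\pi_0\Map(\Sigma^m[\pt],M)$. So there is a map $\Sigma^m[\pt]\to M$ that is onto in cohomology. Its cofiber has smaller cohomology, and we conclude by induction.
\end{proof}

\section{Homotopy fixed points and the proper Tate construction}\label{secTate}

For a spectrum $M$ with $P$-action, let $M^{\tau P}$ denote the geometric fixed points of the associated cofree genuine $P$-spectrum. This is the cofiber of the transfer to $M^{hP}$ from the proper subgroups. It depends only on the groupoid $BP$ and the local system $M$, so it can be formed in families. For $N\trianglelefteq P$, the spectrum $M^{\tau N}$ has a $P/N$-action, and there is a natural map $M^{\tau P}\to(M^{\tau N})^{\tau(P/N)}$. Isotropy separation gives $M^{hP}$ a natural finite filtration with quotients
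\begin{equation}\label{eqFilt}
(M^{\tau Q})_{h(N_P(Q)/Q)},
\end{equation}
one for each conjugacy class of subgroups $Q\leq P$. It begins with the norm $M_{hP}\to M^{hP}$ and ends with $M^{hP}\to M^{\tau P}$.

For a point, the next theorem is Carlsson's \cite{Car}. For coinduced spaces it is the Segal conjecture for smash powers \cite{LNR,BR,Nik}. We deduce the general case from the latter for $P$ of order $p$. See \cite{BS} for an extension in a different direction.

\begin{theorem}\label{thmSegal}
Let $Y$ be a pro-object of $p$-finite spaces with $P$-action. The natural map
\[
\bS[Y^{hP}]\longrightarrow\bS[Y]^{\tau P}
\]
is an equivalence. If $Y$ is $p$-finite, then $\pi_0\bS[Y]^{hP}$ is spanned over $\Z_p$ by the transfers of points of the spaces $Y^{hQ}$, for $Q\leq P$.
\end{theorem}

\begin{proof}
\emph{Step 1: $Y$ is $p$-finite and $P=Z$.} Let $W^\bullet$ be a cosimplicial object of uniformly truncated $p$-finite spaces over $BZ$, and let $\nu$ be a virtual complex bundle on $BZ$. We claim that
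\begin{equation}\label{eqTot}
(\Tot W^\bullet)^\nu\simeq\Tot\bigl((W^\bullet)^\nu\bigr)
\end{equation}
for the $p$-completed Thom spectra. Form the right side in $\cD(\pt)$. The functor $\Map(-,k)$ takes limits in $\cD(\pt)$ to colimits, so the comparison map is an isomorphism on $H^*$ by (P1) and the Thom isomorphism. The inverse limit functor $\cD(\pt)\to\Sp$ preserves limits, which proves \eqref{eqTot}.

Now take $Y^\bullet=\Map(Z^{\bullet+1},Y)$, so that $\Tot Y^\bullet=\Map(EZ,Y)\simeq Y$. Each $Y^n$ has the form $W^p$ with the cyclic action. For such a space the map in the theorem is the Tate diagonal of $\bS[W]$, which is an equivalence by \cite{LNR} or \cite[Theorem III.1.7]{NS}. The source of the map commutes with this totalization by \eqref{eqTot}. So does the target, because
\[
\bS[Y]^{tZ}\simeq\lim_m\Sigma(Y_{hZ})^{-m\lambda}
\]
for a faithful character $\lambda$ \cite[Section 16]{GM}.

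\emph{Step 2: $Y$ is $p$-finite.} Let $Y^\gen$ be the genuine $P$-space with $Q$-fixed points $Y^{hQ}$, and let $M$ be the $p$-completion of $\Sigma^\infty_+Y^\gen$. We show by induction on $|P|$ that $M$ is cofree. Both claims then follow, the second from the tom Dieck splitting. For $P=Z$ this is Step 1.

In general, let $Z\leq P$ be central, and let $E$ be the universal space for the family of subgroups not containing $Z$. Isotropy separation and the Adams isomorphism \cite[II.7]{LMS} give, after $p$-completion, a cofiber sequence of genuine $P/Z$-spectra
\[
\Sigma^\infty_+\bigl((E\times Y^\gen)/Z\bigr)\longrightarrow M^Z\longrightarrow\Sigma^\infty_+(Y^{hZ})^\gen .
\]
For $Z\leq H\leq P$, the $H/Z$-fixed points of $(E\times Y^\gen)/Z$ are $\coprod_Q(Y^{hQ})_{hZ}$, where $Q$ runs over the complements of $Z$ in $H$. This is also $(Y_{hZ})^{h(H/Z)}$, as one sees by projecting to the space of sections of $BH\to B(H/Z)$. So $(E\times Y^\gen)/Z\simeq(Y_{hZ})^\gen$. By induction the outer terms are cofree, hence so is $M^Z$. Therefore
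\[
M^P\simeq(M^Z)^{h(P/Z)}\simeq(M^{hZ})^{h(P/Z)}=M^{hP}.
\]

\emph{Step 3: the general case.} Homotopy fixed points commute with limits. Homotopy orbits commute with cofiltered limits of connective spectra with profinite homotopy groups, since such limits are again connective. By \eqref{eqFilt} and induction on $|P|$, it follows that $\bS[Y]^{\tau P}=\lim_i\bS[Y_i]^{\tau P}$.
\end{proof}

By \eqref{eqFilt}, the spectrum $\bS^{hP}$ is connective. Also, the norm $\bS[Y]_{hP}\to\bS[Y]^{hP}$ is an equivalence whenever $Y^{hQ}$ is empty for all $Q\neq1$.

\section{Cell structures for spaces with Noetherian cohomology}\label{secCells}

Let $X$ be a connected pro-$p$ space. Write $b(X)$ for the supremum of $|P|$ over all monomorphisms $BP\to X$.

\begin{definition}
A \emph{cell} is an object $[BP]\in\cD(X)$ given by a monomorphism $BP\to X$. Let $\cW(X)\subset\cD(X)$ be the smallest full subcategory that contains the nonnegative suspensions of cells and is closed under extensions and retracts. An object $M$ is \emph{cellular} if there is a map $A\to M$ from a finite sum of cells whose cofiber lies in $\Sigma\cW(X)$.
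\end{definition}

Cellular objects lie in $\cW(X)$ and are closed under finite sums. If $M'\to M$ has cellular source and cofiber in $\Sigma\cW(X)$, then $M$ is cellular, by the octahedral axiom. In particular, a retract $M$ of a cellular object $M\oplus M''$ is cellular, since the projection has cofiber $\Sigma M''\in\Sigma\cW(X)$.

\begin{theorem}\label{thmCells}
If $H^*(X)$ is Noetherian and $b(X)<\infty$, then $\bS_X$ is cellular.
\end{theorem}

\begin{proof}
We argue by induction on $b(X)$, using the notation of (P4).

\emph{Step 1: each $[C_f]\in\cD(X)$ is cellular.} Put $C=C_f$, mapping to $X$ by evaluation at the base point. Since $H^*(C)$ is finite over $H^*(X)$, it is Noetherian, and by (P3) the map $C\to X$ takes monomorphisms to monomorphisms. So $b(C)\leq b(X)$.

Choose $Z\leq V$. The group $BZ$ acts on $BV$ by translation and hence on $C$, which gives a principal fibration $BZ\to C\to C'$. The map $BZ\to C$ is a monomorphism, because its composite to $X$ is $f|_{BZ}$. By Proposition \ref{propQuotient}, $H^*(C')$ is Noetherian.

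The pullback to $C$ of a monomorphism $BQ\to C'$ is a map $B\widetilde Q\to C$, where $\widetilde Q$ is a central extension of $Q$ by $Z$. It is a monomorphism, since a subgroup of order $p$ in $\widetilde Q$ either equals $Z$ or injects into $Q$. Thus $b(C')<b(X)$, and $\bS_{C'}$ is cellular by induction. Pulling back to $C$ and pushing forward to $X$ both take cells to cells. Hence $[C]$ is cellular.

\emph{Step 2: $L=\colim_{\cA^{\mathrm{op}}}[C_f]$ is cellular.} Let $L_r$ be the colimit over the objects of rank at most $r$. Then $L=L_r$ for large $r$, and
\[
L_r/L_{r-1}\simeq\bigoplus_{(V,f),\ \operatorname{rk}V=r}\bigl(T(V)\otimes[C_f]\bigr)_{h\Aut(V,f)}.
\]
Here $T(V)$ is the unreduced suspension of the poset of proper nontrivial subgroups of $V$. Its reduced homology is the Steinberg module in degree $r-1$, which is a summand of $\Z_{(p)}[GL(V)]$. So, $p$-locally, the suspension spectrum of $T(V)$ is a retract of $\Sigma^{r-1}GL(V)_+$ as a spectrum with $GL(V)$-action. It follows that $L_r/L_{r-1}$ is a retract of a finite sum of objects $\Sigma^{r-1}[C_f]$. By Step 1, $L_1$ is cellular and $L/L_1\in\Sigma\cW(X)$. Hence $L$ is cellular.

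\emph{Step 3.} As in \cite{Oli}, the same filtration shows that $\lim^s_\cA$ vanishes on diagrams of $k$-vector spaces once $s$ is at least the maximal rank. Now (P4) and the spectral sequence $\lim^s_\cA H^t(C_f)\Rightarrow H^{s+t}(L)$ show that $H^*(X)\to H^*(L)$ has finite kernel and cokernel. The cofiber of $L\oplus[\pt]\to\bS_X$ therefore has finite cohomology, concentrated in positive degrees. It lies in $\Sigma\cW(X)$ by Lemma \ref{lemFreeCells}, so $\bS_X$ is cellular. This argument includes the base case $b(X)=1$, in which $L=0$.
\end{proof}

\begin{lemma}\label{lemAdmissible}
An admissible space satisfies the hypotheses of Theorem \ref{thmCells}.
\end{lemma}

\begin{proof}
The universal coefficient sequence shows that $H^*(X)$ is finite over $H^*(X;\Z)$, hence Noetherian. The groups $H^j(X;\Z)$ with $j>0$ are finite $p$-groups. By finite generation they are all killed by one power $p^a$.

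Let $BP\to X$ be a monomorphism. For any subgroup $Z\leq P$, the ring $H^*(BZ)$ is finite over $H^*(X;\Z)$. So some integral class of positive even degree is nonzero on $BZ$. On a cyclic group containing $Z$, this class generates the cohomology in its degree. Thus $P$ has exponent at most $p^a$. By (P3), the ranks of its elementary abelian subgroups are bounded independently of $P$. A maximal abelian normal subgroup $A\leq P$ therefore has bounded order, and $P/A$ embeds in $\Aut(A)$.
\end{proof}

\section{Duality and Sylow subgroups}\label{secSylow}

In Sections \ref{secSylow}--\ref{secAmbi}, $X$ is a connected space whose homotopy groups are finite $p$-groups. Put $\Pi(x,y)=\bS[\Path(x,y)]$. For a local system $A$ define
\[
A^\vee(x)=\Map(A,\Pi(x,-)),
\]
so that $D_X=\bS_X^\vee$.

\begin{lemma}\label{lemNorm}
Let $f\colon BP\to X$ be a monomorphism. For each $x\in X$ the norm
\[
\colim_{BP}f^*\Pi(x,-)\longrightarrow\lim_{BP}f^*\Pi(x,-)
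\]
is an equivalence. Consequently $[BP]\simeq[BP]^\vee$, and $\Map(\bS_X,[BP])\simeq(f^*D_X)^{hP}$.
\end{lemma}

\begin{proof}
We have $f^*\Pi(x,-)=\bS[Y]$ for the $P$-space $Y$ of paths from $x$ to $f$. A point of $Y^{hQ}$ is a null-homotopy of $f|_{BQ}$, so $Y^{hQ}$ is empty for $Q\neq1$. The norm is then an equivalence by Theorem \ref{thmSegal}. Its source is $[BP](x)$ and its target is $[BP]^\vee(x)$. Take the limit over $x$ and exchange the two limits to obtain the last claim.
\end{proof}

We call a monomorphism $f\colon BS\to X$ \emph{split} if $\e\colon[BS]\to\bS_X$ has a section.

\begin{prop}\label{propSylow}
Let $X$ be admissible. Suppose that $f^*D_X$ is the constant system $\bS$ for every monomorphism $f\colon BP\to X$. Then $X$ has a split monomorphism.
\end{prop}

\begin{proof}
By Lemma \ref{lemNorm}, the spectrum $\Map(\bS_X,[BP])\simeq\bS^{hP}$ is connective for every cell. Hence $\Map(\bS_X,W)$ is connective for all $W\in\cW(X)$. By Theorem \ref{thmCells} and Lemma \ref{lemAdmissible}, there is a cofiber sequence
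\[
\bigoplus_{i=1}^m[BP_i]\xrightarrow{(a_i)}\bS_X\longrightarrow\Sigma W,\qquad W\in\cW(X).
\]
The second map is null, so $\sum a_is_i=1$ for some maps $s_i\colon\bS_X\to[BP_i]$. An endomorphism of $\bS_X$ is invertible exactly when its degree on a fiber is a $p$-adic unit. So some $a_is_i$ is invertible. By adjunction, $a_i$ comes from an endomorphism of $\bS_{BP_i}$, and thus factors through $\e$. Hence $BP_i\to X$ is split.
\end{proof}

\section{The fusion system of a split monomorphism}\label{secFusion}

Fix a split monomorphism $f\colon BS\to X$ and a section $s$ of $\e$. Define a fusion system $\cF$ on $S$ by
\[
\Hom_\cF(P,Q)=\{\ph\colon P\to Q\mid f|_{BQ}\circ B\ph\simeq f|_{BP}\}.
\]
These homomorphisms are injective because $f$ is a monomorphism.

For $g\colon BP\to X$, let $Y_g$ be the fiber of $f$, regarded as a $P$-space through $g$. The pro-$p$ space $Y_g^{hP}$ is the space of lifts of $g$ to $BS$, that is, the fiber of $\Map(BP,BS)\to\Map(BP,X)$ over $g$. It decomposes as
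\[
Y_g^{hP}=\coprod_{[\ph]}Y_{g,\ph},
\]
over the $S$-conjugacy classes of homomorphisms $\ph\colon P\to S$ with $f\circ B\ph\simeq g$. Apply $(-)^{\tau P}$ to the equivariant map $g^*s\colon\bS\to\bS[Y_g]$. By Theorem \ref{thmSegal} we obtain a map $\bS\to\bS[Y_g^{hP}]$ of augmentation $1$. Let $d(g,\ph)\in\Z_p$ be the augmentation of its component in $\bS[Y_{g,\ph}]$. This number depends only on the homotopy class of $g$ and the conjugacy class of $\ph$. For every isomorphism $\alpha\colon P'\to P$ we have
\begin{equation}\label{eqDegree}
\sum_{[\ph]}d(g,\ph)=1,\qquad d(g\circ B\alpha,\ph\alpha)=d(g,\ph).
\end{equation}

\begin{lemma}\label{lemSaturated}
The fusion system $\cF$ is saturated.
\end{lemma}

\begin{proof}
Let $P\leq S$ and let $T$ be a Sylow $p$-subgroup of $\Aut_\cF(P)$. The group $T$ permutes the classes $[\ph]$ and preserves the numbers $d(f|_{BP},\ph)$, whose sum is $1$. So some class $[\ph]$ is fixed by $T$ and has $d(f|_{BP},\ph)$ a unit. Put $Q=\ph(P)$. Since $[\ph]$ is fixed, $\ph T\ph^{-1}\leq\Aut_S(Q)$. Thus $Q$ is fully automized.

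Let $\psi\colon R\to Q$ be an isomorphism in $\cF$ and put $N=N_\psi$. By \eqref{eqDegree}, $d(f|_{BR},\psi)=d(f|_{BP},\ph)$ is a unit. Let $Y$ be the $N$-space $Y_{f|_{BN}}$. The group $N/R$ acts on $Y^{hR}$, and by the definition of $N_\psi$ it preserves the summand $Y_\psi$ indexed by $[\psi]$. Applying $(-)^{\tau R}$ to the $N$-equivariant section gives $N/R$-equivariant maps
\[
\bS\longrightarrow\bS[Y_\psi]\longrightarrow\bS .
\]
Their composite has unit degree, so it is an equivalence. Applying $(-)^{\tau(N/R)}$ shows that $\bS$ is a retract of $\bS[Y_\psi^{h(N/R)}]$. Therefore $Y_\psi^{h(N/R)}$ is nonempty. A point of it is a lift of $f|_{BN}$ to $BS$. This lift is given by a morphism $N\to S$ in $\cF$ whose restriction to $R$ is $S$-conjugate to $\psi$. After conjugating, it extends $\psi$. So $Q$ is receptive.
\end{proof}

\begin{lemma}\label{lemCentric}
If $P\leq S$ is $\cF$-centric, then $BZ(P)\to\Map(BP,X)_{f|_{BP}}$ is an equivalence.
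\end{lemma}

\begin{proof}
Put $A=Z(P)$ and $C=\Map(BP,X)_{f|_{BP}}$. The group $BA$ acts on $BP$ by translation, and hence on $C$. Let $\bar C=C_{hBA}$. This is the inverse limit of a tower of $p$-finite spaces, and we must show that its homotopy groups vanish.

The evaluation map is $BA$-invariant. It gives a family of groupoids $(BP\times C)_{hBA}\to\bar C$, with fiber $BP$, together with a map to $X$. Pull back $s$ and apply $(-)^{\tau P}$ in each fiber. By Theorem \ref{thmSegal} we obtain a section, of augmentation $1$, of the local system on $\bar C$ whose value at $c$ is $\bS[-]$ applied to the fiber over $c$ of
\[
\coprod_{[\ph]}\bigl(\Map(BP,BS)_\ph\bigr)_{hBA}\longrightarrow\bar C .
\]
Here $\ph\in\Hom_\cF(P,S)$, and fibers are formed in pro-$p$ spaces. Each of the finitely many summands is contractible, because $C_S(\ph(P))=\ph(A)$. So for some $c_0$, the local system $c\mapsto\bS[\Path(c_0,c)]$ has a section whose augmentation is a unit.

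Suppose that $n\geq1$ is least with $\pi_n\bar C\neq0$. By the Hurewicz theorem there is a map of pro-$p$ spaces $u\colon\bar C\to K(k,n)$ that is nonzero on $\pi_n$. Let $E\to\bar C$ be the pullback of the path fibration along $u$. The map $u$ carries our section to a section of the fiberwise suspension spectrum of $E$, again with unit augmentation. So $H^n(\bar C)\to H^n(E)$ is injective. But it kills $u$, a contradiction.
\end{proof}

\begin{theorem}\label{thmRecognition}
There is an equivalence $B\cF\simeq X$ under $BS$.
\end{theorem}

\begin{proof}
Consider the full subcategory of spaces over $X$ spanned by the maps $f|_{BP}$ with $P$ centric. The mapping space from $BP$ to $BQ$ is the fiber of $\Map(BP,BQ)\to\Map(BP,X)$ over $f|_{BP}$. By Lemma \ref{lemCentric}, it is the discrete set of $Q$-conjugacy classes in $\Hom_\cF(P,Q)$. So this subcategory is the centric orbit category, and the forgetful functor lifts $P\mapsto BP$. Since $X$ is $p$-complete, (F2) gives a map $h\colon B\cF\to X$ under $BS$.

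The colimit of $s$ over $X$ is a map $t\colon\bS[X]\to\bS[BS]$ with $ft=1$. So $f^*$ is injective on cohomology. By (F1), $h$ is an equivalence once we know that every stable element lies in the image of $f^*$.

There are finitely many homomorphisms from subgroups of $S$ to $S$. Choose $n$ so large that two of them with the same source become homotopic in $X$ as soon as they become homotopic in $\tau_{\leq n}X$. Let $Y'$ be the fiber of $BS\to\tau_{\leq n}X$, a $p$-finite $S$-space. The class $tf\in\pi_0\bS[BS]^{hS}$ is the image of $f^*s$ under the maps $Y_f\to Y'\to BS$. A point of $(Y')^{hP}$ maps to a point of $\Map(BP,BS)$ given by a morphism of $\cF$. By the second part of Theorem \ref{thmSegal},
\[
tf=\sum c_{P,\ph}[P,\ph],\qquad\ph\in\Hom_\cF(P,S),\quad c_{P,\ph}\in\Z_p .
\]
On a stable element $x$ this operator is multiplication by $\sum c_{P,\ph}[S:P]$. That scalar is $1$ modulo $p$, as we see on $H^0$. Hence $x=f^*t^*x$.
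\end{proof}

\section{The dualizing spectrum of a fusion system}\label{secDual}

\begin{theorem}\label{thmDual}
Let $\cF$ be a saturated fusion system on $S$ and let $X=B\cF$. Then $X$ is admissible, $f\colon BS\to X$ is a split monomorphism, and $D_X\simeq\bS_X$.
\end{theorem}

\begin{proof}
By (F1) and (F3), $\pi_1X$ is a finite $p$-group, and the universal cover of $X$ is $p$-complete and stably a retract of the classifying space of a finite $p$-group. So the homotopy groups of $X$ are finite $p$-groups. The map $f$ is a monomorphism by (F1) and (P3).

For each term $[P,\ph]$ of $\omega$, let $i\colon P\to S$ be the inclusion and choose a homotopy $f\circ B\ph\simeq f\circ Bi$. Then $i$ and $\ph$ are finite covering maps over $X$. They induce maps $i_*,\ph_*\colon[BP]\to[BS]$ and transfers $i^!,\ph^!\colon[BS]\to[BP]$. Define endomorphisms of $[BS]$ by
\[
\theta=\sum c_{P,\ph}\,\ph_*i^!,\qquad\theta'=\sum c_{P,\ph}\,i_*\ph^! .
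\]
We have $\e\ph_*=\e i_*$. By (F3), applied to $\omega$ and to its opposite, $\sum c_{P,\ph}\,i_*i^!=1=\sum c_{P,\ph}\,\ph_*\ph^!$. Hence $\e\theta=\e=\e\theta'$. On $H^*([BS])=H^*(BS)$, both $\theta$ and $\theta'$ act as the projection onto the stable elements.

Homotopy classes of maps between connective local systems of finite type form profinite groups, as one sees from the quotients $\tau_{\leq j}(M/p^j)$, and composition is continuous. So the sequence $\theta^{m!}$ converges to an idempotent $e$ with $\e e=\e$. The restriction of $\e$ to the image of $e$ is an isomorphism on $H^*$ by (F1), hence an equivalence. We obtain a section $s$ of $\e$ with $s\e=e$. In the same way $\theta'$ gives an idempotent $e'$ and a section $s'$ with $s'\e=e'$. In particular $f$ is split.

The section makes $H^*(X;\Z_p)$ a summand of $H^*(BS;\Z_p)$ as a module over itself. The second ring is Noetherian, so the first is too. In positive degrees these groups agree with integral cohomology, so $X$ is admissible.

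For a local system $M$ we have $\colim_{BS}f^*M=\colim_X([BS]\otimes M)$ and $\lim_{BS}f^*M=\Map([BS],M)$. Consider the natural map
\[
\nu_M\colon\colim_XM\xrightarrow{\ s'\ }\colim_{BS}f^*M\xrightarrow{\ \Nm\ }\lim_{BS}f^*M\xrightarrow{\ s^*\ }\lim_XM .
\]
For a finite cover, the norm intertwines the transfer in homology with restriction in cohomology, and the induced map in homology with the transfer in cohomology. Hence $\Nm\circ\,\theta'=\theta^*\circ\Nm$.

Take $M=\Pi(x,-)$. Then $\Nm$ is an equivalence by Lemma \ref{lemNorm}, and by continuity $\Nm\circ\,e'=e^*\circ\Nm$ on homotopy groups. The first map in $\nu_M$ is an isomorphism onto the image of $e'$, and the last is an isomorphism on the image of $e^*$. So $\nu_M$ is an equivalence. Its source is $\bS$ and its target is $D_X(x)$, naturally in $x$.
\end{proof}

\section{Ambidexterity}\label{secAmbi}

\begin{lemma}\label{lemAssembly}
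Let $X$ be admissible and let $\cC$ be $1$-semiadditive at $p$. For $M\in\Fun(X,\cC)$ there is a natural equivalence
\[
\colim_X(D_X\otimes M)\simeq\lim_XM .
\]
\end{lemma}

\begin{proof}
The category $\cC$ is tensored over $p$-complete spectra. For a local system $A$ of such spectra, let $\Hom(A,M)\in\cC$ be the limit of $M$ weighted by $A$. Evaluation and parallel transport give maps $A(y)\otimes A^\vee(x)\otimes M(x)\to\Pi(x,y)\otimes M(x)\to M(y)$, and hence a map
\[
\alpha_A\colon\colim_X(A^\vee\otimes M)\longrightarrow\Hom(A,M).
\]
We want $\alpha_A$ to be an equivalence for $A=\bS_X$. Both sides are exact in $A$, so by Theorem \ref{thmCells} it suffices to treat a cell $A=[BP]$, given by $f\colon BP\to X$.

In this case $\Hom(A,M)=(f^*M)^{hP}\simeq(f^*M)_{hP}$, so both sides preserve colimits in $M$. We may thus assume that $M=\Pi(x,-)\otimes c$ with $c\in\cC$. Writing $N=f^*\Pi(x,-)$, the map $\alpha_A$ is now $N^{hP}\otimes c\to(N\otimes c)^{hP}$. The norm maps identify both sides with $N_{hP}\otimes c$, by Lemma \ref{lemNorm} and the hypothesis on $\cC$.
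\end{proof}

The next proof uses an idempotent to convert a bound on dimension into a vanishing statement. This device is due to Jeff Smith, and it is used in a similar way in \cite{KL}.

\begin{prop}\label{propChromatic}
Let $X$ be admissible and $\Sp_{K(n)}$-ambidextrous for all $n\geq1$. Then $f^*D_X$ is the constant system $\bS$ for every monomorphism $f\colon BP\to X$.
\end{prop}

\begin{proof}
Let $c\in\Sp_{K(n)}$ and consider the family $M=\Pi(x,-)\otimes c$. Its colimit is $c$, and by Lemma \ref{lemAssembly} its limit is $D_X(x)\otimes c$. So the $K(n)$-localization of $D_X\otimes c$ is the constant system $c$. Let $D$ be a fiber of $D_X$. Taking $c=K(n)$ shows that $K(n)\otimes D\simeq K(n)$ as spectra.

By Theorem \ref{thmCells} and Lemma \ref{lemNorm}, $D_X$ lies in the thick subcategory generated by the cells. Thus $D$ is bounded below and lies in the thick subcategory generated by completed suspension spectra. Choose a prime $\ell$ not dividing $p(p-1)$. Let $\sigma$ be the cyclic permutation of $D^{\otimes\ell}$, and let $D'$ be the image of the idempotent $1-\frac1\ell\sum_i\sigma^i$. The module $K(n)_*(D^{\otimes\ell})$ has rank one, so $\sigma$ acts on it by an $\ell$-th root of unity in $\mathbb F_p$, that is, trivially. Hence $D'/p$ is $K(n)$-acyclic for all $n\geq0$.

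On the other hand, suspension spectra are harmonic \cite{HR}, so $D'/p$ is harmonic. It is therefore zero. Thus $\sigma$ acts trivially on $H_*(D)^{\otimes\ell}$, which forces $\dim H_*(D)\leq1$. As $D\neq0$, we get $D\simeq\Sigma^d\bS$. Since $\Sigma^dK(n)\simeq K(n)$ for all $n$, we have $d=0$.

So $\xi=f^*D_X$ is an action of $P$ on $\bS$. It lies in the thick subcategory generated by spectra $\bS[Y]$, where $Y$ is a pro-object of $p$-finite $P$-spaces, because the restriction of a cell has this form. Taking $c=L_{K(1)}\bS$ above shows that $\xi$ is $K(1)$-locally trivial. By Proposition \ref{propSpheres} it is trivial.
\end{proof}

\begin{theorem}\label{thmMain}
The classifying space of a saturated fusion system is admissible, and conditions $(i)$--$(iv)$ of Theorem \ref{thmIntro} are equivalent for every admissible space.
\end{theorem}

\begin{proof}
The first claim and $(i)\Rightarrow(ii)$ are Theorem \ref{thmDual}. Lemma \ref{lemAssembly} gives $(ii)\Rightarrow(iii)$. The implication $(iii)\Rightarrow(iv)$ holds because $\Sp_{K(n)}$ is $1$-semiadditive at $p$ \cite{GS,HS}. Finally, assume $(iv)$. Propositions \ref{propChromatic} and \ref{propSylow} provide a split monomorphism, and $(i)$ follows from Lemma \ref{lemSaturated} and Theorem \ref{thmRecognition}.
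\end{proof}

\begin{example}\label{exFake}
Let $p$ be odd and let $N$ be the normalizer of the maximal torus $T\leq SU(2)$. Let $W$ be the complex representation of $N$ induced from the character $z\mapsto z^p$ of $T$, and let $X$ be the $p$-completion of $S(W)_{hN}$. The Gysin sequence gives
\[
H^*(X;\Z_p)=\Z_p[u]/(p^2u),\qquad H^*(X)=k[u]\otimes E(v),\qquad|u|=4,\quad|v|=3 .
\]
So $X$ is admissible, and it has the same cohomology rings at $p$ as the dihedral group of order $2p^2$.

Suppose that $X\simeq B\cF$. The Sylow subgroup has rank one, so it is cyclic. Then $v$ restricts to a nonzero multiple of $xy$, where $|x|=1$ and $|y|=2$, and so $P^1v\neq0$. But the connecting map, which is injective in odd degrees, sends $v$ to a multiple of the Thom class $U$ of $W$. We have $P^1U=0$ because the weights of $W$ are $\pm p$. Hence $X$ is not the classifying space of a saturated fusion system.
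\end{example}

\appendix
\section{Auxiliary results about central quotients and spherical fibrations}

\begin{prop}\label{propQuotient}
Let $BZ\to C\to C'$ be a principal fibration of connected pro-$p$ spaces. If $H^*(C)$ is Noetherian and $BZ\to C$ is a monomorphism, then $H^*(C')$ is Noetherian.
\end{prop}

\begin{proof}
\emph{Step 1.} The image of $H^*(C)$ in $H^*(BZ)$ contains a positive power of the generator $y\in H^2(BZ)$. It is a coideal, since $BZ$ acts on $C$. So some $\zeta\in H^*(C)$ restricts to $y^{p^m}$ for some $m\geq0$.

We claim that $H^*(C)/\zeta$ is finite over a finitely generated subalgebra of $H^{\mathrm{ev}}(C')$. Let $g\colon BV\to C$ be a monomorphism. By (P3), the zero set of $H^{>0}(C')$ in $V\otimes\bar k$ is a union of rational subspaces $W$ on which the map to $C'$ is null. So $g|_{BW}$ factors through $BZ$, by a homomorphism $W\to Z$ that must be injective. Thus $\zeta$ vanishes only at the origin of $W$. By (P3) again, the only homogeneous prime of $H^*(C)$ containing $\zeta$ and the image of $H^{>0}(C')$ is the maximal one. As $H^*(C)$ is Noetherian, the claim follows.

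\emph{Step 2.} Put $R=C^*(C')$. Call an $R$-module \emph{tame} if its homotopy is finite over some finitely generated subalgebra of $H^{\mathrm{ev}}(C')$. Tame modules form a thick subcategory, and we must show that $R$ is tame.

Let $c\colon C'\to B=K(Z,2)$ classify the fibration. Local systems of $k$-modules on $B$ are modules over the commutative algebra $\Lambda=C_*(BZ;k)$, and
\[
\pi_*\Lambda=E(x)\otimes k[\gamma_0,\gamma_1,\dots]/(\gamma_j^p),\qquad|x|=1,\quad|\gamma_j|=2p^j .
\]
Put $\Lambda_j=\tau_{<2p^j}\Lambda$. Its homotopy is the subalgebra generated by $x,\gamma_0,\dots,\gamma_{j-1}$. For a $\Lambda$-module $M$ with finite homotopy, let $G(M)$ be the $R$-module of $k$-linear maps $c^*M\to k$ over $C'$. Thus $G(k)=R$. The composite
\[
G(\Lambda_m)\longrightarrow C^*(C)\longrightarrow\operatorname{cofib}(\zeta)
\]
is an equivalence. Indeed, it is induced by a map of local systems on $C'$ which is $H^{<2p^m}(BZ)\to H^*(BZ)/y^{p^m}$ on fibers. By Step 1, $G(\Lambda_m)$ is tame.

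\emph{Step 3.} Let $M$ be $k$ or some $\Lambda_j$, and let $w\colon M\to\Sigma^dM$ with $d>0$ even. We claim that if $G(\operatorname{fib}w)$ is tame, then so is $G(M)$. The cokernel of $w$ on $\pi_*G(M)$ is a submodule of a shift of $\pi_*G(\operatorname{fib}w)$. So it is finite over a finitely generated subalgebra $A\subset H^{\mathrm{ev}}(C')$. By the graded Nakayama lemma, $\pi_*G(M)$ is finite over $A[w]$.

The ring $H^*(B)$ is a free graded-commutative algebra, hence coherent, and $M$ is built from finitely many copies of $k$. So $\pi_*\End_\Lambda(M)$ is a finitely generated $H^*(B)$-module. Choose generators that include $1$. The matrix of multiplication by $w$ has entries in a finitely generated subalgebra $A_0\subset H^*(B)$, so $w$ is integral over $A_0^{\mathrm{ev}}$. Therefore $\pi_*G(M)$ is finite over the algebra generated by $A$ and $c^*A_0^{\mathrm{ev}}$. This proves the claim.

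\emph{Step 4.} Consider the cofiber of multiplication by $\gamma_j$ on $\Lambda_{j+1}$. Its homotopy consists of two copies of $\pi_*\Lambda_j$, starting in degrees $0$ and $2p^{j+1}+1$. Mapping $\Lambda$ to the generators and truncating identifies both Postnikov pieces with shifts of $\Lambda_j$. So this cofiber is the fiber of a map $\Lambda_j\to\Sigma^{2p^{j+1}+2}\Lambda_j$. By Step 3, if $G(\Lambda_{j+1})$ is tame then so is $G(\Lambda_j)$. Hence $G(\Lambda_0)$ is tame. Finally, $\Lambda_0$ is the fiber of a map $k\to\Sigma^2k$, so $R$ is tame.
\end{proof}

Let $\cK(P)$ be the thick subcategory of spectra with $P$-action generated by the $\bS[Y]$, where $Y$ is a pro-object of $p$-finite $P$-spaces. These categories are closed under restriction and under smashing with virtual representation spheres. Let $N\trianglelefteq P$. By Theorem \ref{thmSegal}, the functor $(-)^{\tau N}$ takes $\cK(P)$ to $\cK(P/N)$, and $M^{\tau P}\simeq(M^{\tau N})^{\tau(P/N)}$ for $M\in\cK(P)$. By a \emph{sphere} we mean an object of $\cK(P)$ with underlying spectrum $\bS$.

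\begin{prop}\label{propSpheres}
If $\xi\in\cK(P)$ is a sphere and $P$ acts trivially on $L_{K(1)}\xi$, then $P$ acts trivially on $\xi$.
\end{prop}

\begin{proof}
\emph{Step 1: if $P=V$ has rank at most $2$, then every sphere is $S^W$ for some $W=\sum_La_L(L-\dim L)$ with $a_L\in\Z$.} Here $L$ runs over nontrivial irreducible real representations, one for each possible kernel.

Put $H=H^*(BV)$. For a generator $M=\bS[Y]$ of $\cK(V)$, the homology of $M_{hV}$ is $\lim_iH_*((Y_i)_{hV})$, so $H^*(M_{hV})$ is unstable. For every $M\in\cK(V)$, it follows that $H^*(M_{hV})$ has a finite filtration, by submodules over $H$ and the Steenrod algebra, whose quotients are shifts of unstable modules. Now $H^*(\xi_{hV})=H\cdot U$ for a Thom class $U$. So it has a nonzero submodule $N$ that is a shift of a finitely generated unstable $H$-module.

Let $H'$ be obtained from $H$ by inverting the Euler classes $y_L$ of the $L$. The algebraic localization theorem \cite{DW1,LZ} identifies $H'\otimes_HN$ with $H'\otimes F$, for a finite module $F$ over the Steenrod algebra. Here $F\neq0$, since the $y_L$ act injectively on $H$. A top class of $F$ gives an element $eU\in H'\cdot U$ that is killed by all positive Steenrod operations, with $e$ not a zero divisor.

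Modulo nilpotents, the numerator of $e$ generates an ideal invariant under the reduced powers. By (P3) it is a product of linear forms over $k$. So $e$ is, modulo nilpotents and up to a scalar, a product of integer powers of the $y_L$. Steenrod operations act on the Thom class of $L$ as they do on $y_L$. After smashing $\xi$ with a virtual representation sphere, we may therefore assume that $e\equiv1$ modulo nilpotents.

Then $e=1$, unless $p$ is odd and $V$ has rank $2$. In that case write $H=E(x_1,x_2)\otimes k[y_1,y_2]$, so that $e=1+x_1x_2g$ for a rational function $g$ of $y_1$ and $y_2$. We have $\beta U=(c_1x_1+c_2x_2)U$ with $c_i\in k$. The equation $\beta(eU)=0$ says that $y_1g$ and $y_2g$ are both constant, so $g=0$.

Thus $U$ is killed by all positive operations, and $H^*(\xi_{hV})\cong H$ over the Steenrod algebra. By \cite{AGM}, the groups $\operatorname{Ext}^{s,t}(k,H)$ over the Steenrod algebra vanish for $t<s$. So $U$ survives the Adams spectral sequence, and it is realized by a map $\xi_{hV}\to\bS$. This map trivializes $\xi$.

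\emph{Step 2: let $1\neq N\trianglelefteq P$ be proper. A sphere $\xi$ is trivial if it is trivial on all proper subgroups and $\xi^{\tau N}$ is trivial as a spectrum with $P/N$-action.}

Under these hypotheses $\xi^{\tau Q}\simeq\bS$ for all $Q\leq P$. By \eqref{eqFilt}, the map $\pi_0\xi^{hP}\to\pi_0\xi^{\tau P}$ is onto. So there is an equivariant map $\theta\colon\bS\to\xi$ for which $\theta^{\tau P}$ is an equivalence. The marks of an element of the completed Burnside ring of a $p$-group are all congruent modulo $p$. Applied to $\theta^{\tau N}$ and the group $P/N$, this shows that $\theta^{\tau N}$ is an equivalence. Applied to the restriction of $\theta$ to $N$, it then shows that $\theta$ is an equivalence.

\emph{Step 3: a sphere that is trivial on all cyclic subgroups is trivial.} We use induction on $|P|$, and may assume that $P$ is not cyclic.

If $P\cong(\Z/p)^2$, write $\xi=S^W$ as in Step 1. For each subgroup $Z$, the spectrum $\xi^{\tau Z}$ is a sphere of dimension $0$. So $\sum_{\ker L\neq Z}a_L=0$ for every $Z$, which forces all $a_L$ to vanish.

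Otherwise $P$ has a central subgroup $Z$ with $P/Z$ not cyclic. By induction $\xi$ is trivial on all proper subgroups. The preimage of a cyclic subgroup of $P/Z$ is proper, so $\xi^{\tau Z}$ is a sphere that is trivial on all cyclic subgroups. By induction it is trivial, and Step 2 applies.

\emph{Step 4.} It remains to prove the proposition for a cyclic group $P\neq1$. By induction $\xi$ is trivial on the maximal subgroup $N$. By Step 1, $\xi^{\tau N}\simeq S^{a(L-\dim L)}$ for a representation $L$ of $P/N$ and some $a\in\Z$. Inflate $L$ to $P$. Then $\xi\simeq S^{a(L-\dim L)}$: this is clear if $N=1$, and otherwise it follows from Step 2 applied to $\xi\otimes S^{-a(L-\dim L)}$.

Suppose that $a\neq0$. Then one of $\xi^{\otimes2}$ and $\xi^{\otimes-2}$ is $S^{b\lambda-2b}$, with $b>0$ and $\lambda$ a nontrivial complex character. Composing $S^0\to S^{b\lambda}$ with a $K(1)$-local trivialization gives a class in $(L_{K(1)}\bS)^{2b}(BP)$. Its image in $KU_p^{2b}(BP)\cong R(P)\otimes\Z_p$ is a unit multiple of $(1-\lambda)^b$, which is nonzero. This image is fixed by the stable Adams operation $\psi^{1+p}$. But that operation acts as $(1+p)^{-b}$ times an automorphism of finite order, so it fixes no nonzero element. Hence $a=0$.
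\end{proof}

\end{document}
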